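\documentclass[10pt]{amsart}
\usepackage{amssymb,mathtools,enumitem}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}[lemma]{Corollary}
\numberwithin{equation}{section}
\setlist[enumerate,1]{label={\upshape(\alph*)},ref=\alph*}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\nl}{nl}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\var}{var}
\renewcommand{\epsilon}{\varepsilon}

\begin{document}

\title{The critical regularity of invariant circles of constant type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
An invariant circle of a smooth area-preserving twist map is a Lipschitz graph. If its rotation number is Diophantine and the graph is regular enough, then it is a smooth KAM circle. We determine how much regularity is enough when the rotation number is of constant type. Every such circle whose derivative is absolutely continuous is a KAM circle. On the other hand, for every number of constant type there is a $C^\infty$ map with an invariant circle that is $C^s$ for all $s<2$ and is not $C^2$. It follows that the critical golden circle of the standard map is not $C^2$. The first result is deduced from a smoothness criterion that needs no arithmetic condition, and which is proved by renormalizing generating functions along a single orbit.
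\end{abstract}

\maketitle

\section{Introduction}

\subsection{How regular can a singular invariant circle be?}

Consider a $C^\infty$ area-preserving twist map of the annulus, and an invariant curve that goes around the annulus. Birkhoff proved that the curve is the graph of a Lipschitz function; see \cite{Herman83}. The curves produced by KAM theory are much better: they are smooth, and the dynamics on them is smoothly conjugate to a Diophantine rotation.

Both kinds of behavior are seen in the same family of maps. As the parameter of the standard map grows, the KAM circle with golden rotation number reaches a critical state and then breaks up. The critical circle has been studied numerically and by renormalization since the work of Shenker and Kadanoff \cite{SK} and MacKay \cite{MacKay}. The computations of Olvera and Petrov \cite{OP} give it a H\"older exponent strictly between $1$ and $2$.

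It is known that a Diophantine circle cannot be singular and very regular at the same time. Above a threshold that depends on the Diophantine exponent, the KAM iteration can be run from the circle itself, and proves that it is $C^\infty$ \cite{SZ,Salamon,GL}. The problem is to locate the true threshold. The basic case is that of rotation numbers of constant type, such as the golden mean. As recorded by Wang \cite[\S1.4.2]{Wang1}, in this case class $C^s$ with $s>4$ is sufficient. In the same paper Wang asks how low the regularity of an irrational circle of a smooth map can be, and obtains a circle of constant type that is at most of class $C^2$. Non-differentiable irrational circles are the subject of \cite{AF} for $C^1$ maps and of the recent preprint \cite{Wang2} for smooth ones.

In this paper we prove that for constant type the threshold is exactly $2$, and that it is attained on the smooth side. For the other Diophantine numbers we lower the known threshold, but we do not determine it.

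\subsection{Precise statements}

Let $\T=\R/\Z$. A \emph{twist map} is an area-preserving diffeomorphism $f$ of $\T\times\R$, isotopic to the identity, whose lift $(x,y)\mapsto(x',y')$ satisfies $\partial x'/\partial y>0$. An \emph{invariant circle} is the graph of a Lipschitz function $\gamma\colon\T\to\R$ that is invariant under $f$. The lift of $f$ acts on the graph by
\[
(x,\gamma(x))\mapsto\big(g(x),\gamma(g(x))\big),
\]
where $g$ is an increasing bi-Lipschitz homeomorphism of $\R$ commuting with integer translations. The rotation number $\omega$ of the circle is that of $g$. We speak of a \emph{KAM circle} if $\gamma$ is $C^\infty$ and $g\circ h(\theta)=h(\theta+\omega)$ for some lift $h$ of a $C^\infty$ circle diffeomorphism.

A number $\omega$ is \emph{Diophantine with exponent} $\tau\ge0$ if there is $\kappa>0$ such that
\begin{equation}\label{e.dioph}
|q\omega-p|\ge\kappa\, q^{-1-\tau}\qquad\text{for all integers $p$ and $q\ge1$.}
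\end{equation}
It is of \emph{constant type} if this holds with $\tau=0$.

\begin{theorem}\label{t.smooth}
Let $\gamma$ be an invariant circle of a $C^\infty$ twist map, with rotation number of constant type. If $\gamma$ is $C^1$ and $\gamma'$ is absolutely continuous, then $\gamma$ is a KAM circle.
\end{theorem}

In particular the conclusion holds if $\gamma$ is $C^2$, or $C^{1,1}$. Nothing is assumed about the conjugacy, and the map need not be close to integrable.

The exponent cannot be lowered, even among the \emph{standard-like} maps
\[
f_\varphi(x,y)\coloneqq\big(x+y+\varphi(x),\ y+\varphi(x)\big).
\]

\begin{theorem}\label{t.sharp}
For every $\omega$ of constant type there is $\varphi\in C^\infty(\T)$ such that $f_\varphi$ has an invariant circle with rotation number $\omega$ that is of class $C^s$ for every $s<2$, but not of class $C^2$.
\end{theorem}

Theorem~\ref{t.smooth} has the following consequence for the standard map, which is $f_\varphi$ with $\varphi(x)=\frac{K}{2\pi}\sin 2\pi x$. Given $\omega$, there is a largest $K\ge0$ for which this map has an invariant circle with rotation number $\omega$. This follows from Birkhoff's Lipschitz estimates and Mather's bound \cite{Mather}. For irrational $\omega$, call the corresponding circle \emph{critical}.

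\begin{corollary}\label{c.critical}
A critical circle of the standard map with rotation number of constant type does not have an absolutely continuous derivative. In particular the critical golden circle is not $C^2$.
\end{corollary}

\subsection{A smoothness criterion}

For a compact interval $J$, let $A_J\colon[-1,1]\to J$ be the increasing affine bijection. The \emph{nonlinearity} of an increasing homeomorphism $\phi$ on $J$ is
\[
\nl(\phi,J)\coloneqq\sup_{|z|\le1}\big|A_{\phi(J)}^{-1}\circ\phi\circ A_J(z)-z\big|.
\]
It involves no derivatives, and it satisfies
\begin{equation}\label{e.nl}
\nl(\phi^{-1},\phi(J))=\nl(\phi,J),\qquad
\nl(\psi\circ\phi,J)\le\nl(\psi,\phi(J))+\nl(\phi,J).
\end{equation}
The \emph{asymptotic nonlinearity} of the dynamics on an invariant circle is
\[
\nl_\infty(g)\coloneqq\lim_{r\to0}\ \sup_{n\in\Z}\ \sup_{|J|\le r}\ \nl(g^n,J).
\]
Our main technical result says that the circle is smooth as soon as this number vanishes.

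\begin{theorem}\label{t.criterion}
For every integer $m\ge1$ there is a universal constant $\epsilon_m>0$ with the following property. If $\gamma$ is an invariant circle of a $C^{10m}$ twist map and $\nl_\infty(g)<\epsilon_m$, then $\gamma$ is $C^m$.
\end{theorem}

The rotation number is arbitrary here. For Diophantine numbers we obtain a gap.

\begin{corollary}\label{c.dioph}
Let $\gamma$ be an invariant circle of a $C^\infty$ twist map, whose rotation number is Diophantine with exponent $\tau$. Then $\gamma$ is a KAM circle in each of the following cases:
\begin{enumerate}
\item\label{i.reg} $\gamma$ is $C^s$ for some $s>2+\tau$;
\item\label{i.gap} $\nl_\infty(g)$ is less than a positive constant that depends only on $\tau$.
\end{enumerate}
\end{corollary}

\subsection{Main ideas of the proofs and organization of the paper}

Follow a short interval along its orbit. In affine coordinates on its images, the action of one step looks like $(b-a)^2/2R$, the energy of a resistor. We merge many consecutive steps into one by eliminating the intermediate points, then pass to a shorter interval, and repeat. Merging amplifies the errors by a fixed power of the number of steps. Rescaling damps their high derivatives by a power that is as large as we like. The low derivatives that could grow are controlled by the hypothesis of Theorem~\ref{t.criterion}. Each round therefore gives a better polynomial approximation of $\gamma$, and no small divisor appears.

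Merging steps is the basic operation of the renormalization picture \cite{SK,MacKay}. The iterated approximation by polynomials is modeled on Campanato's method as used by Caffarelli \cite{Caffarelli}. The combination of rescaling and interpolation of derivatives is in the spirit of Yomdin \cite{Yomdin}.

For Theorem~\ref{t.sharp} we use Herman's observation \cite{Herman83} that it suffices to find a circle map $g$ such that $g+g^{-1}$ is smooth. We build a conjugacy with a higher and higher peak. Each correction is made of true orbit segments, so that it changes the map only at three places. All three lie under the peak, where small scales are magnified and a smooth perturbation can reach them.

Section~\ref{s.chains} sets up the operation of merging. Theorem~\ref{t.criterion} is proved in Section~\ref{s.criterion}. Theorem~\ref{t.smooth} and the corollaries are deduced in Section~\ref{s.smooth}. Section~\ref{s.sharp} contains the construction for Theorem~\ref{t.sharp}, and Section~\ref{s.questions} lists some questions.

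\section{Chains of generating functions}\label{s.chains}

Throughout this section and the next we fix $m\ge1$ and let $k\coloneqq10m$. The letter $C$ denotes constants that depend only on $k$, unless we say otherwise. For a function $E$ on a square, $|D^jE|$ is the largest supremum of its partial derivatives of order $j$, and
\[
\|E\|\coloneqq\max_{1\le j\le k}|D^jE|.
\]

\subsection{Links and chains}

A \emph{link} with \emph{resistance} $R>0$ and \emph{error} $E$ is a $C^k$ function on a square, written as
\[
H(a,b)=\frac1R\Big(\frac{(b-a)^2}{2}+E(a,b)\Big).
\]
If the square is $[-1,1]^2$, we let
\[
[E]\coloneqq\max_{i=1,2}\ \sup_{|z|\le1}|\partial_iE(z,z)|.
\]

Let $\gamma$ be an invariant circle and $J$ an interval. Given integers $0=j_0<j_1<\cdots$, write $A_t\coloneqq A_{g^{j_t}(J)}$, and let
\[
G_t\coloneqq A_t^{-1}\circ g^{j_t-j_{t-1}}\circ A_{t-1}.
\]
This is an increasing homeomorphism of $[-1,1]$. A \emph{chain over} $J$ consists of such a sequence of integers, of links $H_1,H_2,\dots$ on $[-1,1]^2$, and of polynomials $P_0,P_1,\dots$ of degree at most $k-2$, subject to the following condition. The functions
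\[
\eta_t\coloneqq A_t'\cdot(\gamma-P_t)\circ A_t
\]
satisfy, for all $t\ge1$ and $|a|\le 1$,
\begin{equation}\label{e.chain}
\eta_{t-1}(a)=-\partial_1H_t(a,G_t(a)),\qquad
\eta_t(G_t(a))=\partial_2H_t(a,G_t(a)).
\end{equation}

Given polynomials $\phi_t$ of degree at most $k-1$, we obtain a new chain by replacing
\begin{equation}\label{e.gauge}
H_t(a,b)\ \text{ by }\ H_t(a,b)+\phi_{t-1}(a)-\phi_t(b),\qquad
\eta_t\ \text{ by }\ \eta_t-\phi_t'.
\end{equation}
This \emph{change of gauge} does not affect the mixed derivatives of the links, nor their derivatives of order $k$.

\subsection{Merging}

A configuration $(z_0,\dots,z_N)$ is \emph{stationary} for the links $H_1,\dots,H_N$ if
\[
\partial_2H_t(z_{t-1},z_t)+\partial_1H_{t+1}(z_t,z_{t+1})=0\qquad(0<t<N).
\]
By \eqref{e.chain}, every sequence with $z_t=G_t(z_{t-1})$ is stationary for the links of a chain.

\begin{lemma}\label{l.merge}
Let $M\ge2$ and $\varrho>0$. Let $H_1,\dots,H_N$ be links on $[-1,1]^2$ with resistances $R_t\ge\varrho$ and errors $\|E_t\|\le\delta$. Suppose that $R\coloneqq\sum R_t\le2M\varrho$, and that $M^3\delta$ is less than a constant depending only on $k$. Then there is a link $H$ on $[-\frac12,\frac12]^2$, with resistance $R$ and error $E$, such that:
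\begin{enumerate}
\item\label{i.env} every stationary configuration in $[-1,1]$ with $|z_0|,|z_N|\le\frac12$ satisfies
\[
\partial_1H(z_0,z_N)=\partial_1H_1(z_0,z_1),\qquad \partial_2H(z_0,z_N)=\partial_2H_N(z_{N-1},z_N);
\]
\item\label{i.high} $\|E\|\le CM^3\delta$;
\item\label{i.low} if $[E_t]\le\delta'$ for all $t$, then $\osc E\le C(\delta+M^2\delta'+M^6\delta^2)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Multiplying all links by a constant, we assume that $\varrho=1$. Then $N\le2M$. Fix $z_0=a$ and $z_N=b$ in $[-\frac12,\frac12]$. Let $\rho_t\coloneqq R_1+\dots+R_t$ and $L_t\coloneqq a+(b-a)\rho_t/R$. Stationarity reads
\[
\frac{z_t-z_{t-1}}{R_t}-\frac{z_{t+1}-z_t}{R_{t+1}}=-\Phi_t(z),\qquad
\Phi_t\coloneqq\frac{\partial_2E_t(z_{t-1},z_t)}{R_t}+\frac{\partial_1E_{t+1}(z_t,z_{t+1})}{R_{t+1}}.
\]
Equivalently $z=L-\Gamma\Phi(z)$, where $\Gamma$ is the symmetric matrix with entries $\Gamma_{st}=\rho_s(R-\rho_t)/R$ for $0<s\le t<N$.

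In the maximum norm, $\Gamma$ has norm at most $M^2$, while $\Phi$ is bounded by $2\delta$ and is $4\delta$-Lipschitz. So the right hand side is a contraction of $[-1,1]^{N-1}$, and there is a unique stationary configuration $z=L+\zeta$. It satisfies $|\zeta_t|\le2M^2\delta$, and it is a $C^{k-1}$ function of $(a,b)$. Differentiate the equation $\zeta=-\Gamma\Phi(L+\zeta)$. Each $\Phi_t$ depends on only three variables, and the term that contains the highest derivative of $\zeta$ is absorbed by the left hand side. By induction, all derivatives of $\zeta_t$ up to order $k-1$ are bounded by $CM^2\delta\le1$.

Define $H(a,b)\coloneqq\sum_tH_t(z_{t-1},z_t)$. Stationarity and uniqueness give (\ref{i.env}). In particular
\[
\partial_1E(a,b)=\frac{R}{R_1}\big(\partial_1E_1(a,z_1)-\zeta_1\big),
\]
and there is a similar formula for $\partial_2E$. This gives (\ref{i.high}).

Since $(L_t-L_{t-1})/R_t$ does not depend on $t$ and $\zeta_0=\zeta_N=0$, we have
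\[
E(a,b)=\sum_t\frac R{R_t}\Big(\frac{(\zeta_t-\zeta_{t-1})^2}{2}+E_t(z_{t-1},z_t)\Big)
=\sum_t\frac R{R_t}E_t(L_{t-1},L_t)+O(M^6\delta^2).
\]
Go from $(0,0)$ to $(L_{t-1},L_{t-1})$ along the diagonal, and then expand in the second variable. As $|L_t-L_{t-1}|\le R_t/R$, we get
\[
|E_t(L_{t-1},L_t)-E_t(0,0)|\le2\delta'+\delta\,(R_t/R)^2 .
\]
Multiplying by $R/R_t$ and summing, we obtain (\ref{i.low}).
\end{proof}

Note that the term $\delta$ in (\ref{i.low}) is not amplified by $M$.

\subsection{Choosing the gauge}

The next lemma is the place where the smallness of the nonlinearity is used.

\begin{lemma}\label{l.gauge}
Consider a chain with resistances in an interval $[\varrho,8\varrho]$. Suppose that for some $\epsilon>0$ and $\alpha'\le\alpha\le1$, and for all $t$,
\[
|G_t-\id|\le2\epsilon,\quad \partial_{12}E_t(0,0)=0,\quad
|D^jE_t|\le\alpha\ \ (3\le j\le k),\quad |D^kE_t|\le\alpha'.
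\]
Then after a change of gauge, keeping the same resistances, the errors $E_t^*$ satisfy
\[
\|E_t^*\|\le C(\alpha+\epsilon),\qquad [E_t^*]\le C(\alpha'+\epsilon).
\]
\end{lemma}

\begin{proof}
We have $|\partial_{12}E_t|\le2\alpha$, and so $|\partial_{12}H_t|\le3/\varrho$. Therefore \eqref{e.chain} implies, for all $|z|\le 1$,
\begin{equation}\label{e.diag}
|\eta_{t-1}(z)+\partial_1H_t(z,z)|\le6\epsilon/\varrho,\qquad
|\eta_t(z)-\partial_2H_t(z,z)|\le6\epsilon/\varrho .
\end{equation}
These two inequalities are invariant under changes of gauge.

Let $\phi_{t-1}'$ be the Taylor polynomial of degree $k-2$ of $z\mapsto-\partial_1H_t(z,z)$ at $0$, and make the change \eqref{e.gauge}. The Taylor remainder is at most $C\alpha'/\varrho$. By the first inequality in \eqref{e.diag}, all the new functions $\eta_t$ are bounded by $C(\alpha'+\epsilon)/\varrho$. Both inequalities together now give the bound on $[E_t^*]$.

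The function $v(z)\coloneqq\partial_1E_t^*(z,z)$ is bounded by $C(\alpha'+\epsilon)$, and so is its derivative of order $k-1$. Hence so are the intermediate derivatives. Since
\[
\partial_1E_t^*(a,b)=v(a)+\int_a^b\partial_{12}E_t(a,s)\,ds,
\]
the derivatives of $\partial_1E_t^*$ up to order $k-2$ are bounded by $C(\alpha+\epsilon)$. The same argument applies to $\partial_2E_t^*$. Finally, the derivatives of order $k$ of $E_t^*$ are those of $E_t$.
\end{proof}

\section{Proof of the smoothness criterion}\label{s.criterion}

Let $M$ be a large number, depending only on $m$, and set
\[
\lambda\coloneqq M^{-1/m},\qquad\delta\coloneqq M^{-6},\qquad
\delta'\coloneqq M^{-8},\qquad\epsilon=\epsilon_m\coloneqq M^{-9}.
\]
We take $M\ge8$ so large that $\lambda\le\frac14$ and $\epsilon\le\min(\lambda/10,\,10^{-3})$. Finitely many further conditions on $M$ will appear below.

Assume that $\nl_\infty(g)<\epsilon$, and fix $r_*\in(0,1)$ such that
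\begin{equation}\label{e.hyp}
\nl(g^n,J)\le\epsilon\qquad\text{for all $n\in\Z$ and $|J|\le r_*$.}
\end{equation}
By \eqref{e.nl}, every chain over such an interval has $|G_t-\id|\le2\epsilon$. We write $\lambda J$ for the interval with the same center as $J$ and with length $\lambda|J|$.

Say that a chain is \emph{$\varrho$-flat} if its resistances lie in $[\varrho,8\varrho]$ and its errors satisfy $\|E_t\|\le\delta$ and $[E_t]\le\delta'$.

\subsection{The renormalization step}\label{ss.step}

Consider a chain over $J$, where $|J|\le r_*$, with resistances in $[\varrho,\bar M\varrho]$ for some $\bar M\ge2$. Divide its links into consecutive blocks, closing each block as soon as its total resistance reaches $\bar M\varrho$. The totals then lie in $[\bar M\varrho,2\bar M\varrho]$. Suppose that Lemma~\ref{l.merge} applies to every block, and that the errors $E$ of the merged links satisfy
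\begin{equation}\label{e.merged}
\|E\|\le\tfrac1{10},\qquad
\lambda^{j-2}|D^jE|\le\alpha\ \ (3\le j\le k),\qquad
\lambda^{k-2}|D^kE|\le\alpha',
\end{equation}
where $\alpha'\le\alpha$ and $\alpha$ is less than a constant depending only on $k$.

\begin{lemma}\label{l.step}
In this situation there is a chain over $\lambda J$ with resistances in $[\varrho',8\varrho']$, where $\varrho'\coloneqq\bar M\varrho/(2\lambda^2)$, whose errors satisfy
\[
\|E^*\|\le C(\alpha+\epsilon),\qquad[E^*]\le C(\alpha'+\epsilon).
\]
\end{lemma}

\begin{proof}
Keep only the times $j_t$ at which the blocks begin. By \eqref{e.hyp}, at each of these times the coordinate $z$ on the image of $J$ and the coordinate $\hat z$ on the image of $\lambda J$ are related by $z=c_t+\lambda_t\hat z$, with $|c_t|\le\epsilon$ and $|\lambda_t-\lambda|\le\epsilon$. In particular $|z|\le\frac12$ when $|\hat z|\le1$. Express the merged links in the new coordinates, and keep the same polynomials $P_t$. By Lemma~\ref{l.merge}(\ref{i.env}) the relations \eqref{e.chain} hold, so we have a chain over $\lambda J$.

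For each new link $\hat H$, define the resistance by $1/\hat R\coloneqq-\partial_{12}\hat H(0,0)$. Its error $\hat E$ then has $\partial_{12}\hat E(0,0)=0$. If $R$ is the resistance of the merged link, the bounds $\|E\|\le\frac1{10}$ and $\epsilon\le\lambda/10$ show that $\lambda^2\hat R/R\in[\frac12,2]$. Thus $\hat R\in[\varrho',8\varrho']$, and
\[
|D^j\hat E|\le C\lambda^{j-2}|D^jE|\qquad(3\le j\le k).
\]
It remains to apply Lemma~\ref{l.gauge}.
\end{proof}

\begin{lemma}\label{l.flat}
If $M$ is large enough, then the existence of a $\varrho$-flat chain over $J$, where $|J|\le r_*$, implies the existence of a $\varrho'$-flat chain over $\lambda J$, with $\varrho'=M\varrho/(2\lambda^2)$.
\end{lemma}

\begin{proof}
Take $\bar M=M$. By Lemma~\ref{l.merge}, the merged errors satisfy $\|E\|\le CM^3\delta\le\frac1{10}$ and $\osc E\le C\delta$. The Landau--Kolmogorov interpolation inequality gives
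\[
|D^jE|\le C(\osc E)^{1-j/k}\|E\|^{j/k}\le CM^{3j/k}\delta .
\]
Since $k=10m$, it follows that
\[
\lambda^{j-2}|D^jE|\le CM^{(20-7j)/(10m)}\,\delta .
\]
So \eqref{e.merged} holds with $\alpha=CM^{-1/(10m)}\delta$ and $\alpha'=CM^{-5}\delta$. Recall that $\delta'=M^{-2}\delta$ and $\epsilon=M^{-3}\delta$. For large $M$, the two bounds in Lemma~\ref{l.step} are less than $\delta$ and $\delta'$ respectively.
\end{proof}

\subsection{The first chain}

\begin{lemma}\label{l.first}
There is $r>0$ such that over every interval of length $2\lambda r$ there is a $\varrho$-flat chain with $\varrho\ge1$. Moreover we can take $2r\le r_*$.
\end{lemma}

\begin{proof}
In this proof the constants $C'$ and $c'$, and those implicit in $\asymp$, may depend on the map and on the circle.

By \eqref{e.hyp}, replacing an interval of length at most $r_*$ by its central half multiplies the length of its image under $g^n$ by at most $\frac12+\epsilon\le2^{-0.99}$. Hence $|g^n(I)|\le C'|I|^{0.99}$ for all $n\in\Z$ and $|I|\le1$. Let $|J|=2r$, with $r$ small. Applying this inequality to $g^t$ and to $g^{-t}$, we find that the lengths $w_t\coloneqq|g^t(J)|$ satisfy
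\[
c'r^{1.02}\le w_t\le C'r^{0.99}.
\]
Also $w_{t-1}\asymp w_t$, because $g$ is bi-Lipschitz.

Let $S$ be a generating function of the map, so that $y=-\partial_1S(x,x')$ and $y'=\partial_2S(x,x')$. On a uniform neighborhood of the graph of $g$, its derivatives of orders $2$ to $k$ are bounded and $-\partial_{12}S\asymp1$. Take
\[
j_t\coloneqq t,\qquad P_t\coloneqq0,\qquad H_t(a,b)\coloneqq S(A_{t-1}(a),A_t(b)).
\]
This is a chain over $J$. Define the resistances by $1/R_t\coloneqq-\partial_{12}H_t(0,0)\asymp w_t^2$. Then $\partial_{12}E_t(0,0)=0$, and $|D^jE_t|\le C'w_t$ for $3\le j\le k$.

Change the gauge by quadratic polynomials, so that $\eta_t(\pm1)=0$ for all $t$. Since $G_t(\pm1)=\pm1$, the functions $z\mapsto\partial_iE_t(z,z)$ now vanish at $z=\pm1$. Their second derivatives are at most $C'w_t$, so their values and first derivatives obey a bound of the same form. Together with $\partial_{12}E_t(0,0)=0$, this bounds the first and second derivatives of $E_t$ at the origin. We conclude that $\|E_t\|\le C'r^{0.99}$.

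For small $r$, all the resistances lie in an interval $[\varrho,\bar M\varrho]$ with $\varrho\ge1$ and $\bar M\coloneqq r^{-1/10}$. We merge them as in \S\ref{ss.step}. By Lemma~\ref{l.merge}(\ref{i.high}), the merged errors satisfy $\|E\|\le C'r^{0.69}$. So, if $r$ is small enough, \eqref{e.merged} holds with $\alpha=\alpha'=\epsilon$. Since $C\epsilon\le\delta'$ for large $M$, the chain given by Lemma~\ref{l.step} is flat.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem~\ref{t.criterion}]
Fix $x\in\R$ and let $r_n\coloneqq\lambda^{n+1}r$. By Lemmas~\ref{l.first} and~\ref{l.flat}, for each $n\ge0$ there is a $\varrho_n$-flat chain over $[x-r_n,x+r_n]$, where $\varrho_n\ge(M/(2\lambda^2))^n$. By \eqref{e.chain}, this chain has $|\eta_0|\le(2\epsilon+\delta)/\varrho_n\le1/\varrho_n$. In other words, there is a polynomial $P$ of degree at most $k-2$ such that
\[
\sup_{[x-r_n,x+r_n]}|\gamma-P|\le\frac1{r_n\varrho_n}
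\le\frac{(2\lambda^{m+1})^n}{\lambda r}\le C'r_n^{\,m+1/2},
\]
with $C'$ independent of $x$ and $n$.

Therefore the finite differences of $\gamma$ of order $k-1$ and step $t$ are $O(t^{m+1/2})$, uniformly in $x$. Since $k-1>m+\frac12$, this is the classical characterization of the class $C^{m+1/2}$; see \cite[Chapter~2]{DL}.
\end{proof}

\section{Circles with absolutely continuous derivative}\label{s.smooth}

We use the following results about a circle diffeomorphism $g$ with irrational rotation number $\omega$. Let $p_n/q_n$ be the convergents of $\omega$.
\begin{itemize}
\item If $g$ is $C^1$ and $g'$ has bounded variation, then $g$ is topologically conjugate to the rotation (Denjoy), and it is ergodic with respect to Lebesgue measure \cite[Chapter~VII]{Herman79}.
\item Let $\nu$ be the invariant probability measure of $g$, and let $\phi$ have bounded variation on $\T$. Then the Denjoy--Koksma inequality \cite[Chapter~VI]{Herman79} holds:
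\[
\Big|\sum_{0\le j<q_n}\phi\circ g^j-q_n\int\phi\,d\nu\Big|\le\var\phi .
\]
\item Suppose that $\omega$ is Diophantine with exponent $\tau$. If $g$ is $C^s$ with $s>2+\tau$, then the conjugacy is a $C^1$ diffeomorphism \cite{KO}. If $g$ is $C^\infty$, then it is a $C^\infty$ diffeomorphism \cite{Herman79,Yoccoz}.
\end{itemize}

Say that the lift $h$ of a circle homeomorphism is \emph{symmetric} if $\nl(h,I)\to0$ uniformly as $|I|\to0$. For example, $C^1$ diffeomorphisms are symmetric.

\begin{lemma}\label{l.symmetric}
Let $\gamma$ be an invariant circle of a $C^\infty$ twist map, with Diophantine rotation number $\omega$. If $g\circ h(\theta)=h(\theta+\omega)$ with $h$ symmetric, then $\gamma$ is a KAM circle.
\end{lemma}

\begin{proof}
By \eqref{e.nl}, we have $\nl(g^n,h(I))\le\nl(h,I)+\nl(h,I+n\omega)$. Hence $\nl_\infty(g)=0$, and Theorem~\ref{t.criterion} shows that $\gamma$ is $C^\infty$. Then $g$ is a $C^\infty$ diffeomorphism, and so is $h$.
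\end{proof}

The next lemma is known in closely related forms; see \cite{Herman79,AK,NT}. We include the short duality argument.

\begin{lemma}\label{l.return}
Let $g$ be a $C^1$ circle diffeomorphism with irrational rotation number and absolutely continuous derivative. Then $\delta_n\coloneqq\sup|\log(g^{q_n})'|$ tends to $0$.
\end{lemma}

\begin{proof}
Let $\phi\coloneqq\log g'$. We have $\int\phi\,d\nu=0$, since $(g^{q_n})'$ cannot be everywhere larger, or everywhere smaller, than $1$.

A bounded function that annihilates all functions $(v\circ g)g'-v$, with $v\in L^1(\T)$, is $g$-invariant, and so is constant by ergodicity. By the Hahn--Banach theorem, these functions are dense among the integrable functions of zero mean. Given $\epsilon>0$, choose $v$ such that $(v\circ g)g'-v$ is $\epsilon$-close to $\phi'$ in $L^1$. Let $u\colon\R\to\R$ be a primitive of $v$, and let $c\coloneqq\int_\T v$.

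The function $\phi_1\coloneqq u\circ g-u$ is periodic, has $\int\phi_1\,d\nu=c\omega$, and satisfies $\var(\phi-\phi_1)\le\epsilon$. Moreover
\[
\sum_{0\le j<q_n}\phi_1\circ g^j-q_nc\omega=u\circ(g^{q_n}-p_n)-u+c(p_n-q_n\omega),
\]
which tends uniformly to $0$. Applying the Denjoy--Koksma inequality to $\phi-\phi_1$, we obtain $\limsup\delta_n\le\epsilon$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.smooth}]
The map $g$ satisfies the hypotheses of Lemma~\ref{l.return}. Let $h$ be a conjugacy given by Denjoy's theorem. By Lemma~\ref{l.symmetric}, it is enough to prove that $h$ is symmetric.

Let $\beta_n\coloneqq|q_n\omega-p_n|$. Since $\omega$ is of constant type, there is $A$ such that $\beta_{n-1}\le A\beta_n$ for all $n$. Fix a large number $K$. Given a short interval $I=[\theta,\theta+t]$, let $n$ be the least integer with $\beta_n\le t/K$. Then $K\le t/\beta_n\le AK$, and $n\to\infty$ as $t\to0$.

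Put $I_i\coloneqq[\theta+i\beta_n,\theta+(i+1)\beta_n]$. The interval $h(I_{i+1})$ is the image of $h(I_i)$ under $g^{q_n}-p_n$ or under its inverse. So for $0\le i\le AK$, the ratio $|h(I_i)|/|h(I_0)|$ lies between $e^{-AK\delta_n}$ and $e^{AK\delta_n}$. If $t$ is small enough, it follows that
\[
\Big|\frac{h(\theta+s)-h(\theta)}{|h(I_0)|}-\frac s{\beta_n}\Big|\le2\qquad(0\le s\le t).
\]
Thus $\nl(h,I)=O(1/K)$, uniformly in $\theta$. As $K$ is arbitrary, $h$ is symmetric.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c.dioph}]
In case (\ref{i.reg}) the conjugacy is a $C^1$ diffeomorphism, and Lemma~\ref{l.symmetric} applies. In case (\ref{i.gap}), take the constant to be $\epsilon_m$ for an integer $m>2+\tau$. Then Theorem~\ref{t.criterion} reduces this case to the first.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c.critical}]
By the invariant curve theorem \cite{Herman83,GL}, a KAM circle with Diophantine rotation number persists, with the same rotation number, under $C^\infty$-small exact perturbations of an exact twist map. So a critical circle is not a KAM circle, and we conclude by Theorem~\ref{t.smooth}.
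\end{proof}

\section{Proof of sharpness}\label{s.sharp}

Let $g$ be the lift of a circle homeomorphism, and put
\begin{equation}\label{e.herman}
\varphi\coloneqq g+g^{-1}-2\,\id,\qquad\gamma\coloneqq\id-g^{-1}.
\end{equation}
A direct computation shows that the graph of $\gamma$ is invariant under $f_\varphi$, with dynamics $g$. We will construct $g$ as a limit of smooth maps $g_n$, each conjugate to the rotation by $\omega$, in such a way that the corresponding functions $\varphi_n$ converge in $C^\infty$.

\subsection{Gevrey estimates}

In this section $k$ denotes an arbitrary order of differentiation. A family of smooth maps between subsets of Banach spaces is \emph{tame} if there is $C$ such that all its members satisfy
\[
\|D^kF\|\le C^{k+1}(k!)^2\qquad\text{for all $k\ge0$.}
\]
For a parameter $\mu\in(0,1]$, we write $F=O(\mu)$ if $F/\mu$ is tame, with a constant independent of all parameters.

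We use the usual stability properties of Gevrey classes; see \cite{Yamanaka1,Yamanaka2}. Derivatives, products and compositions of tame maps are tame. So is the solution $\pi(a,b)$ of an equation $\pi=\mathcal T(\pi,a,b)$, if $\mathcal T$ is tame and $\|D_\pi\mathcal T\|\le\frac12$. These facts are proved by majorizing derivatives at each point. Hence the resulting constants depend only on the given ones, and not on the spaces.

\subsection{A boundary value problem}

Let $h$ be the lift of a smooth circle diffeomorphism such that, for some $\sigma>0$,
\begin{equation}\label{e.gevrey}
|D^k\log h'|\le(k!)^2\sigma^{-k}\qquad\text{for all $k\ge1$.}
\end{equation}
Let $r\coloneqq\mu\sigma$, and let $q\ge1$ be an integer. Define
\[
u_j(z)\coloneqq h(j\omega+rz),\quad\xi_j\coloneqq h'(j\omega),\quad
R_j\coloneqq\frac1{\xi_j\xi_{j+1}},\quad R\coloneqq\sum_{0\le j<q}R_j .
\]
By \eqref{e.gevrey}, we have $u_j'=r\xi_j(1+O(\mu))$ on $[-5,5]$. So, for small $\mu$,
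\begin{equation}\label{e.m}
u_j(s)-u_j(t)=r\xi_j\,(s-t)\,e^{m_j(s,t)},
\end{equation}
where $m_j$ is a symmetric function on $[-5,5]^2$ and $m_j=O(\mu)$.

Consider the recurrence
\begin{equation}\label{e.EL}
\big[u_{j+1}(z_{j+1})-u_{j+1}(z_j)\big]+\big[u_{j-1}(z_{j-1})-u_{j-1}(z_j)\big]=0 .
\end{equation}
It says that the points $u_j(z_j)$ form an orbit of the standard-like map associated with $h$. We need estimates that are uniform in $q$ and in the sizes of the numbers $\xi_j$.

\begin{lemma}\label{l.bvp}
If $\mu$ is less than an absolute constant, then there are functions $Z_0,\dots,Z_q\colon[-1,1]^2\to[-1,1]$ that solve \eqref{e.EL} for $0<j<q$, and such that $Z_0(a,b)=a$, $Z_q(a,b)=b$ and
\begin{equation}\label{e.incr}
Z_{j+1}-Z_j=(b-a)\,\frac{R_j}{R}\,(1+O(\mu))\qquad(0\le j<q).
\end{equation}
\end{lemma}

\begin{proof}
For a configuration $z=(z_0,\dots,z_q)$ and $0\le i<q$, let
\[
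\Theta_i(z)\coloneqq-m_i(z_i,z_{i+1})-m_{i+1}(z_i,z_{i+1})
+\sum_{l=1}^i\big[m_l(z_l,z_{l+1})-m_l(z_{l-1},z_l)\big].
\]
Then $\Theta_j-\Theta_{j-1}=m_{j-1}(z_{j-1},z_j)-m_{j+1}(z_j,z_{j+1})$ and $R_j/R_{j-1}=\xi_{j-1}/\xi_{j+1}$. In view of \eqref{e.m}, the recurrence \eqref{e.EL} holds whenever the vector of increments $(z_{i+1}-z_i)_i$ is a multiple of $(R_ie^{\Theta_i(z)})_i$.

Write $z_j=a+(b-a)\sum_{i<j}\pi_i$, where $\pi\in\R^q$ has $\ell^1$ norm less than $2$. Since $m_l$ is symmetric, the $l$-th bracket above equals
\[
(b-a)(\pi_{l-1}+\pi_l)\int_0^1\partial_2m_l\big(z_l,\ z_{l-1}+s(z_{l+1}-z_{l-1})\big)\,ds .
\]
So the sum over $l$ is the pairing of a polynomial map with values in $\ell^1$ and a map $O(\mu)$ with values in $\ell^\infty$. Therefore $(\pi,a,b)\mapsto(\Theta_i)_i\in\ell^\infty$ is $O(\mu)$, uniformly in $q$.

It follows that the map $\mathcal T$ with components
\[
\mathcal T_i(\pi,a,b)\coloneqq\frac{R_ie^{\Theta_i}}{\sum_lR_le^{\Theta_l}}=\frac{R_i}R\,(1+O(\mu))
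\]
is tame as a map into $\ell^1$. It takes values in the simplex of probability vectors, and for small $\mu$ it contracts in $\pi$ by a factor $\frac12$. Its fixed point $\pi(a,b)$ is tame, and gives the required solution.
\end{proof}

Let $\tau_j\coloneqq(R_0+\dots+R_{j-1})/R$. Summing \eqref{e.incr} from either end and differentiating, we get
\begin{equation}\label{e.partials}
\partial_aZ_j=(1-\tau_j)(1+O(\mu)),\qquad\partial_bZ_j=\tau_j(1+O(\mu)).
\end{equation}
Also, by \eqref{e.m} and \eqref{e.incr}, if $j$ and $j\pm1$ lie in $\{0,\dots,q\}$ then
\begin{equation}\label{e.kick}
u_{j\pm1}(Z_{j\pm1})-u_{j\pm1}(Z_j)=\pm\frac{r}{R\,\xi_j}\,(b-a)(1+O(\mu)).
\end{equation}
Replacing $\omega$ by $-\omega$, we obtain functions $Z_0,Z_{-1},\dots,Z_{-q}$ with the same properties, and with their own total resistance in place of $R$.

\subsection{The induction}

Let $\omega$ satisfy \eqref{e.dioph} with $\tau=0$. Fix $\mu<\min(\kappa/4,\frac18)$, small enough for Lemma~\ref{l.bvp} and for all the factors $1+O(\mu)$ above to take values in $[\frac12,2]$. From now on the constants $C$, $c$ and $C_k$ may depend on $\omega$, but not on the step $n$.

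Fix a tame function $\chi\colon[-1,1]\to[0,1]$ that equals $1$ on $[-\frac12,\frac12]$ and vanishes near $\pm1$. For $n\ge1$, let
\[
\psi_n(\theta)\coloneqq\theta+c_0\,\chi(\theta)\arctan(n\theta),
\]
where $c_0>0$ is so small that $\psi_n'\ge\frac12$ for all $n$. This is a diffeomorphism of $[-1,1]$ that equals the identity near the endpoints. It satisfies $\psi_n(0)=0$ and $c_0n\le\psi_n'(0)$, while $\psi_n'\le Cn$ everywhere. Since $n/(1+n^2\theta^2)\le C\psi_n'(\theta)$, Cauchy's estimates for this rational function show that $v=\psi_n'$ obeys the pointwise bounds
\begin{equation}\label{e.relative}
|D^kv|\le(Cn)^k(k!)^2\,v\qquad(k\ge1).
\end{equation}
Bounds of this form are preserved by products and by positive linear combinations of positive functions. By the chain rule they imply $|D^k\log v|\le(Cn)^k(k!)^2$, with another constant.

We will define lifts $h_n$ of circle diffeomorphisms and numbers $\sigma_n\in(0,1]$, starting with $h_1=\id$ and $\sigma_1=1$. They will satisfy \eqref{e.gevrey} with $(h,\sigma)=(h_n,\sigma_n)$, and also
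\begin{equation}\label{e.induction}
h_n'\ge4^{-n},\qquad\sigma_nh_n'(0)\ge c^{\,n},\qquad
\sigma_{n+1}=\frac{\mu\,\sigma_n}{C_0\,n},
\end{equation}
where $C_0\ge1$ is a constant.

Suppose that $h=h_n$ and $\sigma=\sigma_n$ are given, and use the notation of the previous subsection. By Dirichlet's theorem there is an integer $1\le q\le1/\sigma$ such that $q\omega$ is within $\sigma$ of an integer. By \eqref{e.dioph} we have $q\ge\kappa/\sigma$, and the \emph{floors}
\[
j\omega+[-r,r],\qquad|j|\le q,
\]
are pairwise disjoint in $\T$. Put $z_j(\theta)\coloneqq Z_j(\psi_n(\theta),\theta)$ for $|j|\le q$. Thus $z_0=\psi_n$ and $z_{\pm q}=\id$. Each $z_j$ is the identity near $\pm1$. By \eqref{e.partials}, its derivative is a convex combination of $1$ and $\psi_n'$, with each term multiplied by a factor $1+O(\mu)$ evaluated at $(\psi_n(\theta),\theta)$. Hence $z_j'\ge\frac14$, and $v=z_j'$ satisfies \eqref{e.relative}.

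Define a circle diffeomorphism $\Psi_n$ by
\[
\Psi_n(j\omega+r\theta)\coloneqq j\omega+rz_j(\theta)\qquad(|j|\le q,\ |\theta|\le1),
\]
and as the identity outside the floors. Let $h_{n+1}\coloneqq h_n\circ\Psi_n$. On the $j$-th floor,
\[
\log h_{n+1}'(j\omega+r\theta)=\log h_n'(j\omega+rz_j(\theta))+\log z_j'(\theta).
\]
The $k$-th derivative of the right hand side with respect to $\theta$ is at most $(C_0n)^k(k!)^2$, for a suitable constant $C_0\ge 1$. So $h_{n+1}$ satisfies \eqref{e.gevrey} with $\sigma_{n+1}=r/(C_0n)$. Moreover $\min h_{n+1}'\ge\frac14\min h_n'$, and
\[
\sigma_{n+1}h_{n+1}'(0)=\sigma_{n+1}\,h_n'(0)\,\psi_n'(0)\ge\frac{c_0\mu}{C_0}\,\sigma_nh_n'(0).
\]
This completes the induction. Note that $\sigma_n\le1/(n-1)!$, so every positive power of $\sigma_n$ decays faster than any exponential.

\subsection{The limit}

Let $g_n(x)\coloneqq h_n(h_n^{-1}(x)+\omega)$, and define $\varphi_n$ by \eqref{e.herman}.

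\begin{lemma}\label{l.converge}
The sequences $(g_n)$ and $(g_n^{-1})$ converge in $C^s$ for every $s<2$, and the sequence $(\varphi_n)$ converges in $C^\infty$.
\end{lemma}

\begin{proof}
We keep the notation of step $n$. The images of the floors under $h_n$ are disjoint, and the $j$-th has length at least $r\xi_j$. So $\sum_{|j|\le q}\xi_j\le1/r$. By convexity,
\[
R\ge q\,\Big(\frac1q\sum_{0\le j<q}\sqrt{\xi_j\xi_{j+1}}\Big)^{-2}\ge q^3r^2,
\qquad\text{and hence}\qquad\frac rR\le C\sigma_n^2 .
\]
The same holds for the total resistance on the negative side.

The maps $g_{n+1}^{\pm1}$ and $g_n^{\pm1}$ agree outside the images of the floors. At the point $x=u_j(z_j(\theta))$ we have
\begin{equation}\label{e.difference}
g_{n+1}^{\pm1}(x)-g_n^{\pm1}(x)=u_{j\pm1}(z_{j\pm1}(\theta))-u_{j\pm1}(z_j(\theta)),
\end{equation}
where $z_{q+1}=z_{-q-1}=\id$. This expression vanishes if $|j\pm1|>q$, and otherwise it is given by \eqref{e.kick}. So its $k$-th derivative with respect to $\theta$ is at most $C_k\sigma_n^2n^k/\xi_j$. The derivative $dx/d\theta$ is at least $r\xi_j/8$, and it satisfies \eqref{e.relative}. Changing variables, we find that on the image of the $j$-th floor
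\begin{equation}\label{e.main}
\big|D^k(g_{n+1}^{\pm1}-g_n^{\pm1})\big|\le C_k\,\frac{\sigma_n^2}{\xi_j}\Big(\frac{n}{\sigma_n\xi_j}\Big)^k\qquad(k\ge0).
\end{equation}

Since $\xi_j\ge4^{-n}$, the $C^0$ norm of $g_{n+1}^{\pm1}-g_n^{\pm1}$ is at most $C^n\sigma_n^2$, and its $C^2$ norm is at most $C^n$. By interpolation, its $C^s$ norm is bounded by a constant times $C^n\sigma_n^{2-s}$. This is summable when $s<2$.

The difference $\varphi_{n+1}-\varphi_n$ is the sum of the two expressions \eqref{e.difference}. By \eqref{e.EL}, it vanishes on the image of the $j$-th floor when $0<|j|<q$. The three remaining floors, $j=0$ and $j=\pm q$, have their centers within $\sigma_n$ of $0$ in $\T$. For these values of $j$, \eqref{e.gevrey} and \eqref{e.induction} give $\sigma_n\xi_j\ge c^{\,n}/e$. So \eqref{e.main} yields
\[
\big|D^k(\varphi_{n+1}-\varphi_n)\big|\le C_k\,4^n\sigma_n^2\,(e\,n\,c^{-n})^k,
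\]
which is summable for every $k$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.sharp}]
Let $g\coloneqq\lim g_n$ and $\varphi\coloneqq\lim\varphi_n$. Then $g$ is the lift of a circle diffeomorphism with rotation number $\omega$, and \eqref{e.herman} holds. So $f_\varphi$ is a $C^\infty$ twist map with an invariant circle $\gamma=\id-g^{-1}$, which is $C^s$ for all $s<2$. By Theorem~\ref{t.smooth}, it remains to show that this is not a KAM circle.

Consider the open arc $K_n\coloneqq h_n((-\sigma_n/2,\sigma_n/2))$, for $n\ge2$. By \eqref{e.gevrey} and \eqref{e.induction}, its length is at least $c^{\,n}/e$. Each $\Psi_l$ moves points by at most $2\mu\sigma_l$, and $\sum_{l\ge n}2\mu\sigma_l\le\sigma_n/2$. Therefore $h_l^{-1}(K_n)\subset[-\sigma_n,\sigma_n]$ for all $l\ge n$. In other words, the invariant probability measure of $g_l$ gives $K_n$ mass at most $2\sigma_n$. Passing to a weak limit, the same is true of the unique invariant probability measure $\nu$ of $g$. Thus $\nu(K_n)/|K_n|\to0$. On a KAM circle the measure $\nu$ has a positive continuous density, so this is impossible.
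\end{proof}

\section{Directions for future research}\label{s.questions}

For Diophantine numbers of exponent $\tau>0$, Corollary~\ref{c.dioph} gives the threshold $2+\tau$, and we do not know whether it is optimal. The term $\tau$ comes entirely from the theory of circle diffeomorphisms, which ignores the fact that $g$ is the restriction of a smooth twist map. Is every $C^2$ circle with Diophantine rotation number a KAM circle?

The proof of Lemma~\ref{l.return} needs $\gamma''$ to be a function. It would be interesting to know whether Theorem~\ref{t.smooth} holds when $\gamma''$ is only a finite measure. This is the regularity of the invariant circles that come from convex caustics of billiards.

Finally, the example of Theorem~\ref{t.sharp} is built from compactly supported perturbations, and the numerical exponents of critical circles \cite{OP} are smaller than $2$. For analytic maps Theorem~\ref{t.smooth} applies, but the threshold could be strictly lower.

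\end{document}
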